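\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\title{Simplex bounds for the moments of the quantization error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the distance to an arbitrary periodic configuration in $\R^d$ with the distance to the vertices of a regular simplex. We prove that, in every dimension, the fourth moment of this distance divided by the square of its second moment is at least as large as in the simplex. No assumption is made on the shape of the Delaunay cells. The proof rests on an exact formula for the quadratic error in terms of Delaunay edges, a monotonicity property of their lengths, and two correlation inequalities. We also obtain simplex bounds involving the separation, the covering radius, and the second nearest neighbor, as well as a closed-form lower bound for the optimal quantization constant. This bound places $E_8$ within $0.4\%$ of optimality among all quantizers, and the Leech lattice within $0.7\%$. It falls short of the bound conjectured by Conway and Sloane, which we do not prove.
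\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Quantization constants and the regular simplex}

For many functionals used to distribute points in Euclidean space, the asymptotic problem reduces to finding a single number. Hardin, Saff, and Vlasiuk \cite{HSV} showed that for a broad class of short-range interactions, the asymptotics on general sets are determined by those on the unit cube. For optimal quantizers the number in question is Zador's constant \cite{Zador,GL},
\[
 c_{p,d}=\lim_{N\to\infty}N^{p/d}\min_{\#\omega_N=N}\int_{[0,1]^d}\dist(z,\omega_N)^p\,dz .
\]
It is known for $d=1$, and for $d=2$ by the moment theorem of Fejes T\'oth \cite{FT}. For $d\ge3$ its value is the subject of Gersho's conjecture \cite{Gersho}; see \cite{AI} for a recent account. The classical lower bound replaces the Voronoi cells by balls:
\begin{equation}\label{eq:sphere}
 c_{2,d}\ \ge\ \frac d{d+2}\,\kappa_d^{-2/d},
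\end{equation}
where $\kappa_d$ is the volume of the unit ball.

For packings and coverings, the analogous comparison with balls was improved by Rogers \cite{Rogers} and by Coxeter, Few, and Rogers \cite{CFR}. They showed that no configuration does better than a hypothetical tiling of space by regular simplices. In 1985 Conway and Sloane \cite{CS} conjectured the same for quantizers, and their bound has served since as the benchmark for new constructions \cite{AA}. A basic difficulty is that the circumcenter of a Delaunay simplex may lie outside it. The natural decomposition of the quantization error into orthogonal simplices then has terms of both signs; compare \cite{EGMN}.

Two recent developments are related. Liu \cite{Liu} improved \eqref{eq:sphere} for lattices, by dividing the Voronoi cell into pyramids and using that it has at most $2(2^d-1)$ facets. General configurations admit no such bound on the number of facets. Mulgund \cite{Mulgund} proved that the regular simplex is extremal for Gaussian maxima over $d+1$ unit vectors, a problem in which the number of competing points is fixed.

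In the present paper we prove comparisons with the regular simplex that hold for all periodic configurations and in all dimensions. To avoid signed decompositions, we use a one-parameter family of tilings that connects the Voronoi tessellation to the Delaunay triangulation.

\subsection{Notation and basic definitions}

A \emph{periodic configuration} $X\subset\R^d$ is a finite nonempty union of translates of a lattice. We write $\rho$ for its number of points per unit volume, $\av{\cdot}$ for the average of a periodic function, and
\[
 q(z)=\dist(z,X)^2 .
\]
The symbol $|\cdot|$ stands for the Euclidean norm, and for the volume of a set in its own dimension (equal to $1$ for a point). We set $H_m=1+\frac12+\dots+\frac1m$ and $a_+=\max\{a,0\}$. Periodizing a configuration in the cube, and conversely restricting a rescaled periodic configuration to the cube, gives the standard identity
\begin{equation}\label{eq:periodic}
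 c_{p,d}=\inf_X\ \rho^{p/d}\av{q^{p/2}} .
\end{equation}

Let $\Delta$ be a regular $d$-simplex with edge length $\sqrt2$. Let $Q$ be the squared distance from a uniformly distributed point of $\Delta$ to the nearest vertex. Then $Q\le d/(d+1)$, and as we recall in Section~\ref{sec:model},
\[
 \E Q=\frac1{d+1}\sum_{k=1}^d\frac k{k+2}=\frac{d+3-2H_{d+2}}{d+1}.
\]
We call $X$ \emph{normalized} if $\av q=\E Q$; this can always be arranged by scaling.

Let $\rho_d^*$ be the sum of the solid angles of $\Delta$ at its vertices, measured as fractions of the full angle, divided by $|\Delta|$. The Conway--Sloane conjecture states that $c_{2,d}\ge(\rho_d^*)^{2/d}\,\E Q$. Equivalently, every normalized $X$ satisfies $\rho\ge\rho_d^*$.

\subsection{Overview of results}

\subsubsection{Comparison of moments}

Our main result says that the quantization error is never more concentrated, in the mean square sense, than it is in the regular simplex.

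\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $X\subset\R^d$ be a normalized periodic configuration. Then
\begin{equation}\label{eq:main}
 \av{(\lambda-q)_+^2}\ \ge\ \E(\lambda-Q)^2\qquad\text{for all }\lambda\ge\frac d{d+1}.
\end{equation}
Consequently, with $\tau_d=\E Q^2/(\E Q)^2$, every periodic configuration satisfies
\begin{equation}\label{eq:ratio}
 \av{q^2}\ \ge\ \tau_d\av q^2,
\end{equation}
and $c_{4,d}\ge\tau_d\,c_{2,d}^2$.
\end{theorem}

The constants $\tau_d$ are rational and are given by \eqref{eq:EQ2}. For example, $\tau_1=9/5$ and $\tau_2=168/125$, and these values are attained by $\mathbb Z$ and by the hexagonal lattice. Even in the plane, \eqref{eq:ratio} does not follow from the moment theorem, which bounds both moments from below. For $d\ge3$ regular simplices do not tile space, and we do not claim that $\tau_d$ is attained. The theorem also shows that in each dimension the Conway--Sloane conjecture implies its analog for $p=4$.

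To see the relation to the conjecture itself, consider for normalized $X$ the inequalities
\begin{equation}\label{eq:family}
 \av{(1-q)_+^j}\ \ge\ \E(1-Q)^j,\qquad j=1,2,\dots
\end{equation}
As $j\to\infty$, the two sides are asymptotic to $\rho(\pi/j)^{d/2}$ and $\rho_d^*(\pi/j)^{d/2}$, so the whole family would imply the conjecture. The case $j=1$ follows from the normalization, and Theorem~\ref{thm:main} gives $j=2$. We have not been able to prove the remaining cases.

\subsubsection{Delaunay edges}

Call $X$ \emph{generic} if for every $y\in\R^d$ the points of $X$ nearest to $y$ are affinely independent. The convex hulls of these sets are the Delaunay simplices. Each $k$-dimensional Delaunay simplex $\sigma$ has a dual Voronoi face $F_\sigma$ of dimension $d-k$, consisting of the points for which all vertices of $\sigma$ are nearest.

For $1\le k\le d$, let $2\ell_k$ be the mean squared edge length of the $k$-dimensional Delaunay simplices. Here the edges of each simplex have equal weights, and the simplices in one period have weights proportional to $|\sigma|\,|F_\sigma|$.

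\begin{theorem}\label{thm:edges}
For every generic periodic configuration,
\[
 \av q=\frac1{d+1}\sum_{k=1}^d\frac k{k+2}\,\ell_k
 \qquad\text{and}\qquad
 \ell_1\le\ell_2\le\dots\le\ell_d .
\]
In particular, $\ell_1\le\av q/\E Q\le\ell_d$.
\end{theorem}

\begin{corollary}\label{cor:three}
Let $X$ be periodic, with separation $\delta$ and covering radius $R$. Let $q^{(2)}(z)$ be the squared distance from $z$ to the second nearest point of $X$. Then
\[
 \frac{\delta^2}2\,\E Q\ \le\ \av q\ \le\ \frac{d+1}d\,R^2\,\E Q,
 \qquad
 \av{q^{(2)}}\le\Bigl(1+\frac2{d+3-2H_{d+2}}\Bigr)\av q .
\]
\end{corollary}

In each of these three inequalities the constant is the one given by the regular simplex.

\subsubsection{A lower bound for the quantization constant}

\begin{theorem}\label{thm:bound}
For all $d\ge1$ and $\alpha>0$,
\[
 c_{2,d}\ \ge\ \frac d{d+2}\,\kappa_d^{-2/d}\,(1+\alpha)^{2/d}
 \left(1+\frac{\alpha(d+1+\alpha)}{(d+2)(d+3-2H_{d+2})}\right)^{-1}.
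\]
\end{theorem}

The following table uses the customary normalization $c_{2,d}/d$. The values from Theorem~\ref{thm:bound} are rounded down. For the last two columns see \cite{CS,AA}; the value for the Leech lattice is a numerical estimate.

\begin{center}
\begin{tabular}{r|c|cc|c|l}
$d$ & bound \eqref{eq:sphere} & $\alpha$ & Theorem~\ref{thm:bound} & conjectured bound & lattice\\ \hline
3 & 0.07697 & 0.25 & 0.07778 & 0.07787 & 0.07854 \ ($A_3^*$)\\
4 & 0.07503 & 0.3 & 0.07595 & 0.07609 & 0.07660 \ ($D_4$)\\
8 & 0.07045 & 0.4 & 0.07141 & 0.07164 & 0.07168 \ ($E_8$)\\
12 & 0.06807 & 0.5 & 0.06891 & 0.06918 & 0.07010 \ ($K_{12}$)\\
16 & 0.06657 & 0.5 & 0.06730 & 0.06759 & 0.06830 \ ($\Lambda_{16}$)\\
24 & 0.06475 & 0.6 & 0.06533 & 0.06561 & 0.06577 \ ($\Lambda_{24}$)
\end{tabular}
\end{center}

In these dimensions the theorem recovers between two thirds and nine tenths of the conjectured improvement over \eqref{eq:sphere}.

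\section{The mixed complex of a periodic configuration}

It suffices to prove all our inequalities for generic configurations. Indeed, let $X$ have covering radius $R$. Regard it as a union of cosets of a lattice that has no nonzero vector shorter than $2R+1$. After any small independent translations of these cosets, the points nearest to a given $y$ lie in distinct cosets. For almost all such translations, any $d+1$ or fewer points from distinct cosets are affinely independent, and no $d+2$ of them lie on a sphere. The perturbed configuration is then generic and has the same density. The functions $q$, $q^{(2)}$ and the numbers $\delta$, $R$ change uniformly little. From now on $X$ is generic.

\subsection{Mixed cells}

The function
\[
 \phi(y)=\max_{a\in X}\bigl(a\cdot y-\tfrac12|a|^2\bigr)=\tfrac12\bigl(|y|^2-q(y)\bigr)
\]
is convex. Its subdifferential $\partial\phi(y)$ is the Delaunay simplex spanned by the points nearest to $y$. For $0<t<1$, every $z\in\R^d$ has a unique representation
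\begin{equation}\label{eq:split}
 z=(1-t)\,y_t+t\,x_t,\qquad x_t\in\partial\phi(y_t).
\end{equation}
Indeed, \eqref{eq:split} says exactly that $y_t$ minimizes the strongly convex function $t\phi(y)+\frac{1-t}2|y|^2-z\cdot y$. It follows that the \emph{mixed cells}
\[
 C_t(\sigma)=(1-t)F_\sigma+t\sigma
\]
tile $\R^d$ as $\sigma$ runs over the Delaunay simplices of all dimensions. This tiling is the mixed complex used by Edelsbrunner in surface design \cite{Edelsbrunner}, and $z\mapsto y_t$ is a proximal map in the sense of Moreau \cite{Moreau}.

Denote by $c_\sigma$ and $R_\sigma$ the circumcenter and circumradius of $\sigma$ in its affine hull. The affine hulls of $\sigma$ and $F_\sigma$ meet orthogonally at $c_\sigma$, although neither set need contain this point. For $z$ in the interior of $C_t(\sigma)$, let $\Pi_t(z)$ be the orthogonal projection onto the linear space parallel to $\sigma$, and let
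\[
 k_t(z)=\dim\sigma=\operatorname{rank}\Pi_t(z).
\]

The volume of $C_t(\sigma)$ is $t^k(1-t)^{d-k}|\sigma||F_\sigma|$, where $k=\dim\sigma$. The volume fractions of the cells add up to $1$ for every $t$, and the polynomials $t^k(1-t)^{d-k}$ are linearly independent. Hence
\begin{equation}\label{eq:binomial}
 \av{\mathbf 1_{\{k_t=k\}}}=B_k(t):=\binom dk t^k(1-t)^{d-k}.
\end{equation}
Moreover, if $z$ is uniformly distributed over a period and conditioned on $k_t(z)=k$, then $\sigma$ has probability proportional to $|\sigma||F_\sigma|$, and $x_t$ is uniform in $\sigma$. This conditional distribution does not depend on $t$. We write $\E_k$ for the corresponding expectation.

We shall use the periodic functions
\[
 p_t=y_t-x_t,\qquad q_t=q(y_t)-t|p_t|^2,\qquad g_t=q(y_t)-|p_t|^2 .
\]
For $z\in C_t(\sigma)$, write $z-c_\sigma=z'+z''$ with $z'$ parallel and $z''$ orthogonal to $\sigma$. Then $x_t=c_\sigma+z'/t$ and $y_t=c_\sigma+z''/(1-t)$. Also $q(y_t)=R_\sigma^2+|y_t-c_\sigma|^2$, so that
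\begin{equation}\label{eq:explicit}
 p_t=\frac{z''}{1-t}-\frac{z'}t,\qquad
 q_t=R_\sigma^2+\frac{|z''|^2}{1-t}-\frac{|z'|^2}t,\qquad
 g_t=R_\sigma^2-\frac{|z'|^2}{t^2}.
\end{equation}
These formulas hold on the closed cells, and for fixed $z$ and $\sigma$ the set of $t$ with $z\in C_t(\sigma)$ is an interval. Thus all three functions are continuous and piecewise smooth in $t$, and $p_t$ is continuous and piecewise affine in $z$. Differentiating, we find that almost everywhere
\begin{gather}
 \partial_tq_t=|p_t|^2,\qquad
 \partial_t\bigl[(1-t)q_t\bigr]=-g_t,\qquad
 t\,\partial_tg_t=2|x_t-c_\sigma|^2,\label{eq:derivatives}\\
 \Pi_t=tI-t(1-t)\nabla p_t.\label{eq:gradient}
\end{gather}
Since $|p_t|\le R$ and $y_t=z+tp_t$, the functions $q_t$ are uniformly bounded and tend to $q$ as $t\to0$. Setting
\[
 b(t)=\av{g_t},\qquad \Phi(t)=\av{q_t},\qquad\Phi(0)=\av q,
\]
we obtain from \eqref{eq:derivatives}
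\begin{equation}\label{eq:Phi}
 \Phi(t)=\frac1{1-t}\int_t^1b(r)\,dr,\qquad
 \av{|p_t|^2}=\Phi'(t)=\frac1{(1-t)^2}\int_t^1\bigl(b(r)-b(t)\bigr)\,dr .
\end{equation}

\subsection{Monotonicity of the edge lengths}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Let $\sigma$ have vertices $a_0,\dots,a_k$ and centroid $\bar a$, and put $S=\sum_{i<j}|a_i-a_j|^2$. For a point $x=\sum\mu_ia_i$ with barycentric coordinates $\mu_i$,
\[
 R_\sigma^2-|x-c_\sigma|^2=\sum_{i<j}\mu_i\mu_j|a_i-a_j|^2 .
\]
If $x$ is uniform in $\sigma$, then $\E\mu_i\mu_j=(1+\delta_{ij})/((k+1)(k+2))$. Together with $\sum_i|a_i-\bar a|^2=S/(k+1)$, this gives
\begin{equation}\label{eq:simplexmoments}
 \E\bigl(R_\sigma^2-|x-c_\sigma|^2\bigr)=\frac S{(k+1)(k+2)},\qquad
 \E|x-\bar a|^2=\frac S{(k+1)^2(k+2)} .
\end{equation}
By definition, $\E_kS=k(k+1)\ell_k$. Hence \eqref{eq:binomial} and \eqref{eq:explicit} yield
\begin{equation}\label{eq:b}
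 b(t)=\sum_{k=0}^db_kB_k(t),\qquad b_0=0,\qquad b_k=\frac k{k+2}\,\ell_k\quad(k\ge1).
\end{equation}
Each $B_k$ has integral $1/(d+1)$, so the formula for $\av q$ follows from \eqref{eq:Phi} at $t=0$.

Next, $tB_k'=kB_k-(k+1)B_{k+1}$, where $B_{d+1}=0$. Therefore $tb'(t)=\sum_{k\ge1}k(b_k-b_{k-1})B_k(t)$. Average the last identity in \eqref{eq:derivatives} and compare the coefficients of $B_k$:
\[
 k(b_k-b_{k-1})=2\,\E_k|x-c_\sigma|^2\ \ge\ 2\,\E_k|x-\bar a|^2=\frac{2b_k}{k+1}.
\]
The inequality holds because the centroid minimizes the second moment, and the last equality is \eqref{eq:simplexmoments}. Thus $(k+2)(k-1)b_k\ge k(k+1)b_{k-1}$. For $k\ge2$ this is $\ell_k\ge\ell_{k-1}$.
\end{proof}

\begin{remark}
The lattice $\mathbb Z^3\cup\bigl(\mathbb Z^3+(\frac12,\frac12,\frac12)\bigr)$ has $\ell_1=13/32$ and $\ell_2=\ell_3=5/12$. The formula gives the known value $\av q=19/128$. The proof shows that $\ell_k=\ell_{k-1}$ exactly when every $k$-dimensional Delaunay simplex has its circumcenter at its centroid.
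\end{remark}

The number $\ell_1$ has a second interpretation. Divide each Voronoi cell into pyramids whose bases are its facets and whose apex is the corresponding point of $X$. A Delaunay edge $\sigma$ gives two such pyramids, each of volume $|\sigma||F_\sigma|/(2d)$. Therefore
\begin{equation}\label{eq:cone}
 2\ell_1\ \text{ is the average of }|\sigma|^2\text{ over these pyramids, weighted by volume.}
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Clearly $2\ell_1\ge\delta^2$. For a $d$-dimensional Delaunay simplex,
\[
 S=(d+1)\sum_i|a_i-\bar a|^2\le(d+1)^2R_\sigma^2\le(d+1)^2R^2,
\]
so $\ell_d\le(d+1)R^2/d$. The first two inequalities now follow from Theorem~\ref{thm:edges}.

For the third, suppose $0\in X$, and let $a$ be joined to $0$ by a Delaunay edge. A point of the corresponding pyramid has the form $z=(1-s)y$ with $y\cdot a=|a|^2/2$. Thus
\[
 q^{(2)}(z)-q(z)\le|z-a|^2-|z|^2=s|a|^2 .
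\]
The mean of $s$ over the pyramid is $1/(d+1)$. By \eqref{eq:cone}, $\av{q^{(2)}-q}\le2\ell_1/(d+1)$, and it remains to use $\ell_1\le\av q/\E Q$.
\end{proof}

\section{Comparison with the regular simplex}

In the regular simplex, the squared distance to the nearest vertex is an explicit integral of a binomial counting process. We form the same integral from the dimensions $k_t$ of an arbitrary configuration. We then show that the resulting function has a large correlation with $q$ and a small second moment.

\subsection{The simplex as a counting process}\label{sec:model}

Realize $\Delta$ as the convex hull of an orthonormal basis $e_0,\dots,e_d$, and let $c_k=(e_0+\dots+e_k)/(k+1)$. The vectors $c_k-c_{k-1}$ are pairwise orthogonal, with squared lengths $1/(k(k+1))$. The simplex is the union of congruent copies of the chamber
\[
 \Bigl\{e_0+\sum_{k=1}^du_k(c_k-c_{k-1}):\ 1\ge u_1\ge\dots\ge u_d\ge0\Bigr\},
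\]
in which $e_0$ is the nearest vertex.

Let $\xi_1,\dots,\xi_d$ be independent and uniform on $[0,1]$. Let $u_1\ge\dots\ge u_d$ be the numbers $1-\xi_j$ in decreasing order, and put $K_t=\#\{j:\xi_j\le t\}$. We may then take
\begin{equation}\label{eq:Q}
 Q=\sum_{k=1}^d\frac{u_k^2}{k(k+1)}=\int_0^1\frac{K_t}{K_t+1}\,2(1-t)\,dt .
\end{equation}
The standard moments of uniform order statistics give
\begin{equation}\label{eq:EQ2}
 \E Q^2=\frac{d!}{(d+4)!}\sum_{j,k=1}^d\frac{(d+1-M)(d+2-M)(d+3-m)(d+4-m)}{j(j+1)\,k(k+1)},
\end{equation}
where $m=\min\{j,k\}$ and $M=\max\{j,k\}$.

Let $b_*$ and $\Phi_*$ be defined by \eqref{eq:b} and \eqref{eq:Phi} with all $\ell_k=1$. Thus $b_*(t)=\E[K_t/(K_t+2)]$, which is increasing in $t$. Put $a(t)=\E[K_t/(K_t+1)]$. Comparing the coefficients of $B_k$ shows that $2a=2b_*+tb_*'$, whence
\begin{equation}\label{eq:ab}
 2a=b_*+(tb_*)',\qquad 2ta=(t^2b_*)',\qquad 2(1-t)a=b_*+\bigl(t(1-t)b_*\bigr)' .
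\end{equation}
The last identity and \eqref{eq:Q} give $\E Q=\int_0^1b_*=\Phi_*(0)$, the value stated in the introduction.

For $t,v\in(0,1)$, set
\[
 s=\frac{vt}{1-t+vt}\in(0,t).
\]
For a function $\Psi$ on $[0,1)$ define
\begin{equation}\label{eq:L}
 \mathcal L_{t,v}\Psi=\Psi(0)-(t-s)\left[\frac{\Psi(s)-\Psi(0)}s+(1-t)\Psi'(s)\right].
\end{equation}

\begin{lemma}\label{lem:model}
$\E\bigl[v^{K_t}Q\bigr]=(1-t+vt)^d\,\mathcal L_{t,v}\Phi_*$.
\end{lemma}

\begin{proof}
We have $\E v^{K_t}=(1-t+vt)^d$. Under the probability measure with density proportional to $v^{K_t}$, the $\xi_j$ remain independent. Each is distributed as the image of a uniform variable under the map $h$ that is affine on $[0,s]$ and on $[s,1]$, with $h(0)=0$, $h(s)=t$, $h(1)=1$. By \eqref{eq:Q} and \eqref{eq:ab}, the expectation of $Q$ under this measure is
\begin{align*}
 \int_0^12(1-h)h'a\,dr
 &=\frac ts\int_0^s2a\,dr-\frac{t^2}{s^2}\int_0^s2ra\,dr+\frac{(1-t)^2}{(1-s)^2}\int_s^12(1-r)a\,dr\\
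 &=\frac ts\bigl[\Phi_*(0)-(1-s)\Phi_*(s)+sb_*(s)\bigr]-t^2b_*(s)+\frac{(1-t)^2}{1-s}\bigl[\Phi_*(s)-sb_*(s)\bigr].
\end{align*}
Substituting $b_*(s)=\Phi_*(s)-(1-s)\Phi_*'(s)$ turns this into
\[
 \frac ts\bigl[\Phi_*(0)-\Phi_*(s)\bigr]+\Phi_*(s)-(1-t)(t-s)\Phi_*'(s)=\mathcal L_{t,v}\Phi_* .\qedhere
\]
\end{proof}

\subsection{Correlation between the error and the dimension}

\begin{lemma}\label{lem:drift}
If $X$ is normalized, then $\Phi'(t)\ge\Phi_*'(t)$ for $0<t<1$.
\end{lemma}

\begin{proof}
The ratio $\theta(t)=b(t)/b_*(t)$ is the average of $\ell_1,\dots,\ell_d$ with weights proportional to $\frac k{k+2}\binom dk\bigl(\frac t{1-t}\bigr)^k$. Its derivative with respect to $\log\frac t{1-t}$ is the covariance of $\ell_k$ and $k$ under these weights. By Theorem~\ref{thm:edges} this covariance is nonnegative, so $\theta$ is nondecreasing.

Put $J=\int_t^1(b_*(r)-b_*(t))\,dr$, so that $0\le J\le\E Q$. Then
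\[
 \int_t^1\bigl(b(r)-b(t)\bigr)\,dr=\theta(t)J+\int_t^1\bigl(\theta(r)-\theta(t)\bigr)b_*(r)\,dr .
\]
The last integral is nonnegative. It is also at least the same integral over $[0,1]$, which equals $(1-\theta(t))\E Q$ because $\int_0^1b=\av q=\E Q$. Hence it is at least $(1-\theta(t))_+J$, and the right-hand side is at least $J$. The claim follows from \eqref{eq:Phi}.
\end{proof}

\begin{proposition}\label{prop:one}
If $X$ is normalized, then for all $t,v\in(0,1)$,
\[
 \av{v^{k_t}q}\ \le\ \E\bigl[v^{K_t}Q\bigr].
\]
\end{proposition}

\begin{proof}
With $s$ as above, consider the map
\[
 Tz=(1-t)\,y_s(z)+t\,x_s(z).
\]
By the uniqueness in \eqref{eq:split}, it is a bijection of $\R^d$ that commutes with the periods of $X$. It maps $C_s(\sigma)$ affinely onto $C_t(\sigma)$. For $\dim\sigma=k$, its Jacobian there is
\[
 \Bigl(\frac ts\Bigr)^k\Bigl(\frac{1-t}{1-s}\Bigr)^{d-k}=v^{-k}(1-t+vt)^d .
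\]
A change of variables gives
\begin{equation}\label{eq:change}
 \av{v^{k_t}q}=(1-t+vt)^d\av{q\circ T}.
\end{equation}

Fix $z$ and let $f(r)=q(y_s-rp_s)$. Then $f(0)=q_s+s|p_s|^2$, $f(s)=q(z)$, and $f(t)=q(Tz)$. The function $f(r)-r^2|p_s|^2$ is concave, because $\phi$ is convex. Since $0<s<t$,
\[
 f(t)-t^2|p_s|^2\le f(0)+\frac ts\bigl(f(s)-s^2|p_s|^2-f(0)\bigr).
\]
Rearranged, this reads
\begin{equation}\label{eq:pointwise}
 q(Tz)\le q(z)-(t-s)\left[\frac{q_s(z)-q(z)}s+(1-t)|p_s(z)|^2\right].
\end{equation}
Averaging and using \eqref{eq:Phi}, we get $\av{q\circ T}\le\mathcal L_{t,v}\Phi$.

Finally, $\Phi(0)=\Phi_*(0)$, and $\Phi'\ge\Phi_*'$ by Lemma~\ref{lem:drift}. By \eqref{eq:L}, these facts imply $\mathcal L_{t,v}\Phi\le\mathcal L_{t,v}\Phi_*$. The proposition follows from \eqref{eq:change} and Lemma~\ref{lem:model}.
\end{proof}

\subsection{Correlation between the dimensions at two times}

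By \eqref{eq:binomial}, $k_t$ and $K_t$ have the same distribution for each $t$. Their joint distributions differ in general: when circumcenters fall outside their simplices, $t\mapsto k_t(z)$ need not be monotone, and the projections $\Pi_t(z)$ need not commute. The next proposition shows that the discrepancy has a definite sign.

We use the classical fact that the determinant is a null Lagrangian. If $u:\R^d\to\R^d$ is Lipschitz and periodic and $M$ is a constant matrix, then
\begin{equation}\label{eq:null}
 \av{\det(M+\nabla u)}=\det M .
\end{equation}
For smooth $u$ this holds because every minor of $\nabla u$ is the divergence of a periodic field. The general case follows by mollification.

\begin{proposition}\label{prop:two}
For $0<r\le t<1$ and $v,w\in(0,1)$,
\[
 \av{v^{k_r}w^{k_t}}\ \le\ \E\bigl[v^{K_r}w^{K_t}\bigr].
\]
\end{proposition}

\begin{proof}
The symmetric matrix $A=I-(1-w)\Pi_t$ has determinant $w^{k_t}$, and its eigenvalues are at least $w$. Hence $N=wA^{-1/2}\Pi_rA^{-1/2}$ is positive semidefinite, has rank $k_r$, and has norm at most $1$. Therefore, almost everywhere,
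\[
 \det\bigl(I-(1-w)\Pi_t-w(1-v)\Pi_r\bigr)=\det A\,\det\bigl(I-(1-v)N\bigr)\ \ge\ w^{k_t}v^{k_r}.
\]
By \eqref{eq:gradient} and \eqref{eq:null}, the average of the left-hand side is
\[
 \bigl(1-(1-w)t-w(1-v)r\bigr)^d=\bigl(vwr+w(t-r)+1-t\bigr)^d=\E\bigl[v^{K_r}w^{K_t}\bigr].\qedhere
\]
\end{proof}

\subsection{The moment inequality}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be normalized. In analogy with \eqref{eq:Q}, define
\[
 \widehat q(z)=\int_0^1\frac{k_t(z)}{k_t(z)+1}\,2(1-t)\,dt .
\]
Then $\widehat q\le d/(d+1)\le\lambda$. By \eqref{eq:binomial}, $\av{\widehat q}=\E Q=\av q$. Since $1/(k+1)=\int_0^1v^k\,dv$,
\[
 1-\widehat q=\int_0^1\!\!\int_0^1v^{k_t}\,2(1-t)\,dv\,dt,\qquad
 1-Q=\int_0^1\!\!\int_0^1v^{K_t}\,2(1-t)\,dv\,dt .
\]
Integrating Propositions~\ref{prop:one} and~\ref{prop:two} therefore gives
\[
 \av{q(1-\widehat q)}\le\E\bigl[Q(1-Q)\bigr],\qquad
 \av{(1-\widehat q)^2}\le\E(1-Q)^2 .
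\]
As the three means agree, these inequalities say that $\av{q\,\widehat q}\ge\E Q^2\ge\av{\widehat q^{\,2}}$. Using the equality of the means once more,
\[
 \av{(\lambda-q)(\lambda-\widehat q)}\ \ge\ \E(\lambda-Q)^2\ \ge\ \av{(\lambda-\widehat q)^2}.
\]
Because $\lambda-\widehat q\ge0$, we have pointwise
\[
 (\lambda-q)_+^2\ \ge\ 2(\lambda-q)(\lambda-\widehat q)-(\lambda-\widehat q)^2 .
\]
Averaging proves \eqref{eq:main}.

In particular $\av{(\lambda-q)^2}\ge\E(\lambda-Q)^2$, that is, $\av{q^2}\ge\E Q^2$. By scaling, \eqref{eq:ratio} holds for every periodic configuration. Multiplying it by $\rho^{4/d}$ and applying \eqref{eq:periodic} gives $c_{4,d}\ge\tau_dc_{2,d}^2$.
\end{proof}

\section{Lower bound for the quantization constant}

The inequality $\ell_1\le\av q/\E Q$ says that the facets of the Voronoi cells are, on average, close to the points of $X$. A cell can therefore be made rounder by erecting a pyramid on each facet, and we compare the enlarged cell with a ball. The foot of the perpendicular to a facet may lie outside that facet, in which case its pyramid leans over the neighboring ones. Nevertheless, the pyramids never overlap.

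\begin{lemma}\label{lem:pyramids}
Let $0\in X$ have Voronoi cell $V$, with facets $F_a=\{y\in V:y\cdot a=|a|^2/2\}$. For any $\alpha>0$, the cell $V$ and the pyramids
\[
 P_a=\conv\Bigl(F_a\cup\Bigl\{\frac{1+\alpha}2\,a\Bigr\}\Bigr)
\]
have pairwise disjoint interiors.
\end{lemma}

\begin{proof}
An interior point of $P_a$ has the form
\begin{equation}\label{eq:pyramid}
 z=(1-s)y+s\,\frac{1+\alpha}2\,a,\qquad y\in F_a,\quad0<s<1 .
\end{equation}
It satisfies $2z\cdot a=(1+\alpha s)|a|^2$, so $z\notin V$.

Suppose that $z$ is also interior to a different pyramid $P_{a'}$, with parameters $y'$ and $s'$. Distinct facets have distinct outer normals, so $a\cdot a'<|a||a'|$. Since $y'\in V$,
\[
 (1+\alpha s)|a|^2=2z\cdot a<(1-s')|a|^2+s'(1+\alpha)|a||a'| .
\]
Hence $(\alpha s+s')|a|<(1+\alpha)s'|a'|$, and by symmetry $(\alpha s'+s)|a'|<(1+\alpha)s|a|$. Multiplying these inequalities gives
\[
 0>(\alpha s+s')(\alpha s'+s)-(1+\alpha)^2ss'=\alpha(s-s')^2,
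\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
In the notation of Lemma~\ref{lem:pyramids}, let $V_a=\conv(F_a\cup\{0\})$. Then $|P_a|=\alpha|V_a|$. For a uniform point \eqref{eq:pyramid} of $P_a$, the point $y$ is uniform in $F_a$, and $s$ is independent of $y$ with density $d(1-s)^{d-1}$. Thus $(1-s)y$ is uniform in $V_a$, and
\[
 \E\,s(1-s)=\frac d{(d+1)(d+2)},\qquad \E\,s^2=\frac2{(d+1)(d+2)} .
\]
Expanding $|z|^2$ and using $y\cdot a=|a|^2/2$, we obtain
\begin{equation}\label{eq:pyramidmoment}
 \frac1{|P_a|}\int_{P_a}|z|^2\,dz=\frac1{|V_a|}\int_{V_a}|z|^2\,dz+\frac{(1+\alpha)(d+1+\alpha)}{(d+1)(d+2)}\cdot\frac{|a|^2}2 .
\end{equation}

Let $a_1,\dots,a_N$ represent $X$ modulo its lattice, which has covolume $N/\rho$. Let $W_i$ be the union of the Voronoi cell of $a_i$ and the pyramids erected on its facets. By Lemma~\ref{lem:pyramids}, $\sum_i|W_i|=(1+\alpha)N/\rho$. Summing \eqref{eq:pyramidmoment} with the help of \eqref{eq:cone} gives
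\begin{equation}\label{eq:upper}
 \frac{\sum_i\int_{W_i}|z-a_i|^2\,dz}{\sum_i|W_i|}=\av q+\frac{\alpha(d+1+\alpha)}{(d+1)(d+2)}\,\ell_1 .
\end{equation}

Among sets of a given volume, the ball centered at $a_i$ has the least second moment about $a_i$. Hence
\[
 \int_{W_i}|z-a_i|^2\,dz\ \ge\ \frac d{d+2}\,\kappa_d^{-2/d}\,|W_i|^{1+2/d}.
\]
By Jensen's inequality, the left-hand side of \eqref{eq:upper} is then at least
\[
 \frac d{d+2}\,\kappa_d^{-2/d}\Bigl(\frac{1+\alpha}\rho\Bigr)^{2/d}.
\]
By Theorem~\ref{thm:edges}, $\ell_1\le(d+1)\av q/(d+3-2H_{d+2})$, so the right-hand side of \eqref{eq:upper} is at most
\[
 \av q\left(1+\frac{\alpha(d+1+\alpha)}{(d+2)(d+3-2H_{d+2})}\right).
\]
Comparing the last two expressions and using \eqref{eq:periodic} completes the proof.
\end{proof}

\section{Further directions}

\noindent\textbf{Higher moments.}
The Conway--Sloane conjecture would follow from \eqref{eq:family} for arbitrarily large $j$. The case $j=2$ required the correlation of $q$ with the dimension at a single time. For larger $j$, the same approach calls for correlations with several times at once. The obstacle to iterating Proposition~\ref{prop:one} is that the right-hand side of \eqref{eq:pointwise} does not inherit the concavity property of $q$ that was used to derive it.

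\medskip
\noindent\textbf{Faces of higher codimension.}
Theorem~\ref{thm:bound} enlarges a cell only over its facets, and uses only the bound on $\ell_1$. It is natural to ask for an analog of Lemma~\ref{lem:pyramids} for faces of every codimension, which would bring the whole sequence $\ell_1\le\dots\le\ell_d$ into play.

\end{document}
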